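\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\homs}[2]{\ensuremath{\#_{#1}\textsc{HomsTo}{#2}}}
\newcommand{\plhoms}[2]{\ensuremath{\#_{#1}\textsc{PartLabHomsTo}{#2}}}
\newcommand{\nump}[1]{\ensuremath{\#_{#1}\mathsf{P}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\setlist[enumerate]{label=(\alph*),itemsep=0pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}

\title{Counting Homomorphisms \\ Modulo Prime Powers}
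\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\homs{k}{H}$, the problem of counting the homomorphisms to a fixed graph or relational structure~$H$ modulo an integer~$k$. For prime~$k$, its complexity was classified by G\"obel, Lagodzinski and Seidel when $H$ is a tree, and by Bulatov and Kazeminia when $H$ is any graph. Higher prime powers remained open even for trees, and general structures remained open even for $k=2$.

Our main result states that, for every finite relational structure~$H$ and every~$r$, the problem $\homs{2^r}{H}$ is either computable in polynomial time or $\nump{2^r}$-complete, by a decidable criterion. This gives a dichotomy for all graphs and all moduli that are not divisible by the square of an odd prime. For trees we obtain an explicit dichotomy for every modulus. Both results use a theorem, valid for all primes~$p$, which identifies counting modulo~$p^r$ with finitely many pinned counting problems modulo~$p$. We do not classify general graphs modulo odd prime powers. We show that this is equivalent to classifying all counting constraint satisfaction problems modulo odd primes.
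\end{abstract}

\section{Introduction}\label{sec:intro}

Colourings, independent sets and the solutions of constraint satisfaction problems are all homomorphisms from an input~$G$ to a fixed target~$H$. The complexity of counting them exactly is known. Dyer and Greenhill~\cite{DG} determined it for graphs, and Bulatov~\cite{Bul} and Dyer and Richerby~\cite{DR} for finite relational structures. We consider the problem \homs{k}{H} of computing $|\Hom(G,H)|$ modulo a fixed integer~$k\ge2$.

For a prime~$p$, Faben and Jerrum~\cite{FJ} observed that the count modulo~$p$ does not change if $H$ is replaced by the substructure~$H^\varrho$ induced by the fixed points of an automorphism~$\varrho$ of order~$p$. Repeating this step as long as possible gives a structure~$H^{*p}$ that is unique up to isomorphism. G\"obel, Lagodzinski and Seidel~\cite{GLS} proved that, when $H^{*p}$ is a tree, \homs{p}{H} is tractable if this tree is a star and $\nump{p}$-complete if it is not. The strongest result for graphs is the following.

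\begin{theorem}[Bulatov and Kazeminia~\cite{BK22}]\label{thm:BK}
Let $p$ be a prime and $H$ a graph. If every component of $H^{*p}$ is a single vertex or a complete bipartite graph, then \homs{p}{H} is computable in polynomial time; otherwise it is $\nump{p}$-complete.
\end{theorem}

This leaves two questions. The first concerns prime powers, which behave differently from primes: the path~$P_4$ on four vertices is tractable modulo~$2$ and hard modulo~$4$~\cite{GLS}. The second concerns targets other than graphs, for which the complexity of computing the parity has remained open~\cite{KB25,BK25}. The questions turn out to be closely connected. We need two definitions to state our results.

\begin{definition}\label{def:reduced}
A substructure of~$H$ is \emph{$p$-reachable} if it arises from~$H$ by zero or more steps, each passing to the fixed points of an automorphism of order~$p$ of the current structure. Let $n_p(F,H)$ be the number of isomorphisms from~$F$ onto $p$-reachable substructures of~$H$. We call~$F$ an \emph{order~$p^r$ reduced form} of~$H$ if $p^r$ does not divide $n_p(F,H)$.
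\end{definition}

For $r=1$ the only reduced form is~$H^{*p}$. For larger~$r$ there can be several.

A \emph{partially $F$-labelled structure} is a structure in which some elements are \emph{pinned} to elements of~$F$. Its homomorphisms to~$F$ are required to respect the pins.

\begin{definition}\label{def:gadget}
Let $J$ be a partially $F$-labelled structure with two distinguished elements, its \emph{terminals}. Form the bipartite graph whose sides are two copies of~$F$, where $a$ is adjacent to~$b$ if an odd number of homomorphisms $J\to F$ map the terminals to $(a,b)$. We call~$J$ a \emph{$P_4$-gadget for~$F$} if this graph can be turned into~$P_4$, together with any number of isolated vertices, by repeatedly passing to the fixed points of a side-preserving automorphism of order~$2$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $H$ be a finite relational structure and let $r\ge1$. If no order~$2^r$ reduced form of~$H$ has a $P_4$-gadget, then \homs{2^r}{H} is computable in polynomial time; otherwise it is $\nump{2^r}$-complete. Given $H$ and~$r$, it is decidable which case holds.
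\end{theorem}

The case $r=1$ classifies parity constraint satisfaction over all finite domains. For graphs, Theorems~\ref{thm:BK} and~\ref{thm:main} combine as follows.

\begin{corollary}\label{cor:graphs}
Let $H$ be a graph and suppose that $k$ is not divisible by the square of an odd prime. Then \homs{k}{H} is computable in polynomial time or $\nump{p}$-hard for some prime $p\mid k$, by a decidable criterion.
\end{corollary}

For trees we need no restriction on the modulus. Call a forest \emph{$p$-prunable} if it can be turned into a disjoint union of stars by repeatedly deleting $p$~leaves that have a common neighbour.

\begin{theorem}\label{thm:trees}
Let $H$ be a forest and let $k=\prod_i p_i^{r_i}$ with distinct primes~$p_i$. If, for every~$i$, all order~$p_i^{r_i}$ reduced forms of~$H$ are $p_i$-prunable, then \homs{k}{H} is computable in polynomial time. It is $\nump{p_i}$-hard for every~$i$ for which this condition fails.
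\end{theorem}

As an example, let $H$ consist of $q\ge2$ paths of length two with a common end. Its $p$-reachable subtrees that are not stars keep $j\ge2$ of these paths, where $j\equiv q\pmod p$. Such a subtree~$F$ is not prunable, and $n_p(F,H)=q(q-1)\cdots(q-j+1)$. For the least admissible~$j$, only the first two factors can be divisible by~$p$. So \homs{k}{H} is tractable if $k\mid q(q-1)$ and hard otherwise.

Prime powers enter our proofs through the following problem.

\begin{problem}\leavevmode
\begin{description}[font=\normalfont\itshape,itemsep=0pt]
\item[Name.] \plhoms{p}{F}.
\item[Parameter.] A prime~$p$ and a structure~$F$.
\item[Input.] A partially $F$-labelled structure~$J$.
\item[Output.] $|\Hom(J,F)| \pmod p$.
\end{description}
\end{problem}

\begin{theorem}\label{thm:powers}
Let $H$ be a structure, $p$ a prime and $r\ge1$. Then \homs{p^r}{H} is polynomial time Turing equivalent to the finite collection of problems \plhoms{p}{F}, where $F$ ranges over the order~$p^r$ reduced forms of~$H$.
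\end{theorem}

\subsection{Modular counting}\label{sec:modular}

The class \nump{k} consists of the functions in $\#\mathsf P$ taken modulo~$k$. All our reductions are polynomial time Turing reductions. By the Chinese remainder theorem, counting modulo~$k$ is equivalent to counting modulo each of the prime powers in its factorisation. If $f\in\#\mathsf P$, then $\binom{f}{p^i}\in\#\mathsf P$, and by Lucas' theorem its residue modulo~$p$ is the $i$-th digit of~$f$ in base~$p$. Hence every $\nump{p}$-hard problem is $\nump{p^r}$-hard; see Beigel and Gill~\cite{BG}.

\subsection{Related work}

Theorem~\ref{thm:BK} was preceded by dichotomies modulo~$2$ for trees~\cite{FJ}, cactus graphs~\cite{GGR14}, square-free graphs~\cite{GGR16} and $K_4$-minor-free graphs~\cite{FGRZ}, and by the dichotomies of~\cite{GLS,KB19,LGCF} for all primes. On the Boolean domain, all moduli were treated by Faben~\cite{Fab} and, with weights, by Guo, Huang, Lu and Xia~\cite{GHLX}.

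The work closest to Theorem~\ref{thm:main} is that of Bulatov and Kazeminia. In~\cite{BK22} they obtain gadgets from a description of the automorphisms of direct powers of a graph. In~\cite{KB25} they show that this description fails for general structures, and they introduce reductions by multi-sorted automorphisms. In~\cite{BK25} they classify three-element and conservative structures modulo~$2$, and they find symmetries of an instance by solving a constraint problem over a symmetric group. We use all three ideas.

\subsection{Beyond graphs and prime moduli}

\paragraph{Pinning}
The residue of $a^{p^{r-1}}$ modulo~$p^r$ depends only on the residue of~$a$ modulo~$p$. We move from the $p^{r-1}$-th power of a count to the count itself by gluing copies of the input along more and more elements. The error in each step is a count with an additional symmetry, so a recursion of depth~$r$ suffices.

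\paragraph{The algorithm}
Modulo~$2$ we alternate between two operations on the instance. One deletes values that are excluded by a relaxation over a finite group. The other passes to the fixed points of an automorphism of order~$2$. We prove that this solves every instance, unless the target has a $P_4$-gadget.

\paragraph{Gadgets}
The powers of an instance on which the algorithm gets stuck can have complicated automorphisms. We find a part of such an instance, of the form $R\times X$, for which the relevant automorphisms of $R\times X^m$ are coordinate permutations up to a group of odd order. This suffices to produce a gadget. The argument is modelled on Fitting's lemma and the Krull--Schmidt theorem. Its tools are the counting and cancellation arguments of Lov\'asz~\cite{Lov67,Lov71}, an averaging argument for automata due to Friedman~\cite{Fri} (see also Kari~\cite{Kari}), and the dual Ramsey theorem. Our use of the latter resembles Zhuk's use of the Hales--Jewett theorem for singleton algorithms~\cite{Zhuk}.

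\subsection{Odd prime powers}

One would like a dichotomy for all graphs and all moduli. We do not prove one: general graphs modulo~$p^r$, with $p$ odd and $r\ge2$, remain open. We show that these problems include, up to Turing equivalence, \homs{p}{A} for every structure~$A$. By Theorem~\ref{thm:powers}, a classification of the latter problems is also all that is missing.

\subsection{Organisation}

Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thm:powers} is proved in Section~\ref{sec:pinning}. Section~\ref{sec:poly} describes the algorithm. In Section~\ref{sec:factors} we decompose the instances on which it gets stuck, and in Section~\ref{sec:hard} we turn them into gadgets. Section~\ref{sec:dichotomy} assembles the dichotomy theorems, and Section~\ref{sec:odd} deals with the remaining case.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Structures}
We write $[n]=\{1,\dots,n\}$. Structures are finite, have a finite relational signature and may be empty. Graphs are simple, and a single vertex counts as a star. We regard a target graph as a structure with one symmetric relation. This does not change the problem, since the orientation of an input is irrelevant and an input with a loop has no homomorphism. An \emph{involution} is an automorphism of order~$2$. By Cauchy's theorem, there is none if and only if the automorphism group has odd order.

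\paragraph{Diagrams}
A \emph{shape} is a finite directed multigraph, whose vertices we call \emph{nodes}. A \emph{diagram}~$X$ of this shape has a finite set~$X_v$ for every node~$v$ and a map $\alpha\colon X_u\to X_v$ for every arc $\alpha\colon u\to v$. The sets are regarded as disjoint, and $|X|$ is their total size. A homomorphism between diagrams of the same shape consists of maps $X_v\to Y_v$ that commute with the arcs. Subdiagrams, quotients and products are formed node by node. The diagram~$\one$ has one element at every node. A \emph{solution} of~$X$ is a homomorphism $\one\to X$, that is, a choice of one element at each node that respects the arcs.

A diagram \emph{over}~$K$ is a diagram together with a homomorphism to~$K$. Equivalently, it is a diagram whose nodes are the elements of~$K$, whose arcs are $k\to\alpha k$, and whose sets are the fibres of this homomorphism. Every statement about diagrams therefore applies over~$K$. The \emph{pullback} of~$X$ to~$K$ is $K\times X$, regarded as a diagram over~$K$. Its automorphisms have the form $(k,x)\mapsto(k,\gamma_kx)$. We call them \emph{families} of automorphisms of~$X$ \emph{indexed by}~$K$.

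\paragraph{Distinguished elements}
The following applies both to structures and to diagrams. A \emph{marked} object $(J,\bar u)$ carries a tuple of elements, possibly empty and possibly with repetitions. Homomorphisms of marked objects preserve this tuple. We write $J_X(\bar x)$ for the number of homomorphisms $(J,\bar u)\to(X,\bar x)$. \emph{Gluing} two marked objects along their marks multiplies these numbers. So does taking products of targets.

\begin{lemma}[Faben and Jerrum~\cite{FJ}]\label{lem:fix}
If $\varrho$ is an automorphism of $(X,\bar x)$ of prime order~$p$, then $J_X(\bar x)\equiv J_{X^\varrho}(\bar x)\pmod p$ for all marked~$J$.
\end{lemma}
\begin{proof}
Under composition with~$\varrho$, the homomorphisms whose image is not contained in~$X^\varrho$ fall into orbits of size~$p$.
\end{proof}

The next lemma is due to Lov\'asz~\cite{Lov67}. For modular versions see~\cite{FJ,GGR16,GLS,BK22}.

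\begin{lemma}\label{lem:lovasz}
Each of the following conditions implies $(X,\bar x)\cong(Y,\bar y)$.
\begin{enumerate}
\item $J_X(\bar x)=J_Y(\bar y)$ for all marked~$J$.
\item Neither object has an automorphism of order~$p$, and $J_X(\bar x)\equiv J_Y(\bar y)\pmod p$ whenever $J$ is a quotient of one of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Every homomorphism factors uniquely into a quotient map and an injective homomorphism. By induction on~$|J|$, the hypothesis therefore also holds for the numbers of injective homomorphisms. For $J=(X,\bar x)$ the first of these numbers is $|\Aut(X,\bar x)|$, which is positive and, in case~(b), not divisible by~$p$. By symmetry there are injective homomorphisms in both directions. As the objects are finite, these are isomorphisms.
\end{proof}

We need a marked version of Lov\'asz's cancellation law~\cite{Lov71}.

\begin{lemma}\label{lem:cancel}
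Let $X,W$ be diagrams and $\pi\in\Aut(X\times W)$. There is a family~$\gamma$ of automorphisms of~$X$ indexed by~$W$ such that $\gamma_wx=x'$ whenever $\pi(x,w)=(x',w)$.
\end{lemma}
\begin{proof}
List the pairs in question as $(\bar x,\bar w)$ and their images as $(\bar x',\bar w)$. Then $J_X(\bar x)J_W(\bar w)=J_X(\bar x')J_W(\bar w)$ for all~$J$. If $J$ is a diagram over~$W$ whose marks lie over~$\bar w$, then $J_W(\bar w)>0$, and so $J_X(\bar x)=J_X(\bar x')$. These two numbers count the homomorphisms over~$W$ to the pullback of~$X$, marked in the two ways. Apply Lemma~\ref{lem:lovasz}(a) over~$W$.
\end{proof}

\paragraph{Independent sets}
All our hardness results come from one problem.

\begin{theorem}[G\"obel, Lagodzinski and Seidel~\cite{GLS}; Faben~\cite{Fab} for $a=b=1$]\label{thm:bis}
Let $p$ be a prime that does not divide~$ab$. Given a bipartite graph with sides $V_L,V_R$, it is $\nump{p}$-complete to compute $\sum_I a^{|I\cap V_L|}b^{|I\cap V_R|}$ modulo~$p$, where $I$ ranges over its independent sets.
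\end{theorem}

\section{Homomorphisms of partially labelled structures}\label{sec:pinning}

Fix $H$, $p$ and~$r$, and let $M=p^{r-1}$. Recall that $a\equiv b\pmod p$ implies $a^M\equiv b^M\pmod{p^r}$, and that $a^M\equiv a\pmod p$.

Two tuples $\bar a,\bar b\in H^t$ have the same \emph{type} if $J_H(\bar a)\equiv J_H(\bar b)\pmod p$ for all marked~$J$. The type of a tuple determines the equalities and relations that hold among its entries. It also determines the types of its subtuples, as we can add isolated marks to~$J$. A type is \emph{essential} if the number of its tuples is not divisible by~$p^r$.

\begin{lemma}\label{lem:reachable}
Let $F$ be the substructure of~$H$ induced by the entries of~$\bar a$. Then $F$ is $p$-reachable if and only if $J_H(\bar a)\equiv J_F(\bar a)\pmod p$ for all~$J$. In that case the type of~$\bar a$ contains exactly $n_p(F,H)$ tuples.
\end{lemma}
\begin{proof}
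Necessity follows from Lemma~\ref{lem:fix}. For sufficiency, reduce $(H,\bar a)$ until it has no automorphism of order~$p$. The result contains~$F$ and, by Lemma~\ref{lem:lovasz}(b), is isomorphic to~$F$. So it equals~$F$. Applying the equivalence to other tuples, we see that $\bar b$ has the type of~$\bar a$ exactly when $\bar a\mapsto\bar b$ is an isomorphism onto a $p$-reachable substructure.
\end{proof}

\begin{lemma}\label{lem:essential}
Every essential type contains a tuple that lies in a $p$-reachable substructure~$F$ with $p^r\nmid n_p(F,H)$.
\end{lemma}
\begin{proof}
Among all tuples of essential type that have a prefix of the given type, choose~$\bar b$ with the largest number of distinct entries. Let $\tau$ be its type and $F$ the substructure it induces.

For a marked structure $(J,\bar u)$, encode a homomorphism $s\colon J\to H$ by the tuple that lists $s(\bar u)$ and then all values of~$s$. Consider the homomorphisms with $s(\bar u)\in\tau$ that take some value outside $s(\bar u)$. Their codes form a union of types, none of which is essential. Hence
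\[
\sum_{\bar c\in\tau}J_H(\bar c)\equiv|\tau|\,J_F(\bar b)\pmod{p^r}.
\]
For $M$ glued copies of~$J$ this gives $|\tau|J_H(\bar b)^M\equiv|\tau|J_F(\bar b)^M\pmod{p^r}$. As $p^r\nmid|\tau|$, we get $J_H(\bar b)\equiv J_F(\bar b)\pmod p$. Lemma~\ref{lem:reachable} completes the proof.
\end{proof}

\begin{restated}{thm:powers}
\homs{p^r}{H} is polynomial time Turing equivalent to the collection of problems \plhoms{p}{F}, where $F$ ranges over the order~$p^r$ reduced forms of~$H$.
\end{restated}
\begin{proof}
Let $F\subseteq H$ be a $p$-reachable order~$p^r$ reduced form, let $\bar a$ enumerate it, and let $\tau$ be the type of~$\bar a$. Choose $J^1,\dots,J^n$ that separate~$\tau$ from the other types of this length. Modulo~$p^r$, the indicator function of~$\tau$ is
\[
\chi(\bar c)=\prod_{i=1}^n\Bigl(1-\bigl(J^i_H(\bar c)-J^i_H(\bar a)\bigr)^{p-1}\Bigr)^M .
\]
After identifying elements with the same pin and adding isolated marks, an instance of \plhoms{p}{F} asks for some $J_F(\bar a)$ modulo~$p$. We have
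\[
\sum_{\bar c}\chi(\bar c)J_H(\bar c)^M\equiv n_p(F,H)\,J_F(\bar a)^M\pmod{p^r}.
\]
Expanding~$\chi$ and gluing, we write the left side as a fixed integer combination of numbers $|\Hom(G,H)|$. The right side determines $J_F(\bar a)$ modulo~$p$. This gives one direction.

For the other direction, a \emph{task of level~$\ell$} consists of a structure~$J$, a $p$-group~$P$ acting on~$J$ by automorphisms, a $P$-invariant set $U\subseteq J$, and a $P$-invariant set $\Lambda\subseteq H^U$. We require that membership in~$\Lambda$ depends only on the equalities between entries, and that all $P$-orbits in~$\Lambda$ have size at least~$p^\ell$. The \emph{value} of the task is $\sum_{c\in\Lambda}J_H(c)$ modulo~$p^r$, where the elements of~$U$ are the marks. An input of \homs{p^r}{H} is a task of level~$0$, with $P$ trivial and $U$ empty. A task of level~$r$ has value~$0$, since $J_H$ is constant on orbits.

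Given a task of level $\ell<r$, form a chain $U=U_0\subset\dots\subset U_n=J$ by adding one $P$-orbit at a time. Let
\[
Z_i=\sum_{c\in H^{U_i},\ c|_U\in\Lambda}J_H(c)^M .
\]
The value of the task is~$Z_n$, as its summands are $0$ or~$1$. Since $\Lambda$ is a union of types, $Z_0\equiv\sum_{\tau\subseteq\Lambda}|\tau|J_H(c_\tau)^M\pmod{p^r}$ for any choice of $c_\tau\in\tau$. Only essential types contribute. By Lemmas~\ref{lem:essential} and~\ref{lem:fix}, each contribution is found with one oracle call.

It remains to compute $Z_i-Z_{i+1}$. Let $O=U_{i+1}\setminus U_i$, and let $J'$ consist of $M$ copies of~$J$ glued along~$U_i$. Then $Z_i$ counts the homomorphisms $J'\to H$ whose restriction to~$U$ lies in~$\Lambda$. Among them, $Z_{i+1}$ counts those that agree on all $M$ copies of~$O$. Let $U'$ consist of~$U$ and these copies. Let $\Lambda'$ consist of the assignments on~$U'$ that restrict to~$\Lambda$ and do not agree on all the copies. The group $P'=P\times\Z_M$ acts on~$J'$, with $\Z_M$ rotating the copies. The stabiliser of a member of~$\Lambda'$ projects to a subgroup of index at least~$p^\ell$ in~$P$, and it meets~$\Z_M$ in a proper subgroup. Its index is therefore at least~$p^{\ell+1}$. Thus $Z_i-Z_{i+1}$ is the value of the task $(J',P',U',\Lambda')$ of level $\ell+1$.

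The recursion has depth~$r$. Throughout it, $|P|\le M^r$, the size of~$U$ is bounded by a constant, and $J$ has linear size. So it runs in polynomial time.
\end{proof}

\section{Polynomial time tractable structures}\label{sec:poly}

In Sections~\ref{sec:poly}--\ref{sec:hard} we study \plhoms{2}{F} for a fixed structure~$F$. Let $d\ge2$ bound the size of~$F$ and of each of its relations. A diagram is \emph{small} if all its sets have size at most~$d$.

For a finite set~$A$, let $\Phi A$ be the free group on~$A$ in the variety generated by the symmetric group~$S_{d^2}$. This is a finite group, whose elements we treat as words in the letters of~$A$ and their inverses. Every map from~$A$ to a subgroup of~$S_{d^2}$, or to some~$\Phi A'$, extends uniquely to a group homomorphism on~$\Phi A$. The \emph{exponent sum} of a word is defined modulo the exponent of~$S_{d^2}$. Applying~$\Phi$ at every node turns a diagram~$X$ into a diagram of groups~$\Phi X$.

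\begin{definition}
A \emph{relaxed solution} of~$X$ is a solution of~$\Phi X$. An element $x\in X_v$ is \emph{supported} if some relaxed solution passes through it, that is, has the one-letter word~$x$ as its value at~$v$. The diagram~$X$ is \emph{supported} if all its sets are non-empty and all its elements are supported.
\end{definition}

The exponent sum of a relaxed solution is constant on each component of the shape, and different components are independent. In a supported diagram we therefore can, and always do, choose relaxed solutions with exponent sum~$1$ at all nodes.

Let $V(X)$ be the set of nodes with $|X_v|\ge2$, and call~$X$ \emph{non-trivial} if $V(X)\ne\emptyset$. For a set~$V$ of nodes, $Y|V$ is the graph on the elements of~$Y$ at these nodes in which $y$ is adjacent to~$\alpha y$ for all arcs~$\alpha$ within~$V$. We call~$X$ \emph{connected} if it is non-trivial and $X|V(X)$ is a connected graph.

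\begin{lemma}\label{lem:supp}
Let $X$ and $K$ be supported diagrams.
\begin{enumerate}
\item Homomorphic images of~$X$ are supported. All arcs of~$X$ are surjective, so no arc enters $V(X)$ from outside.
\item Pullbacks of~$X$ are supported. A diagram that is supported over~$K$ is supported. In particular, $K\times X$ is supported.
\item Suppose that $|X_v|\le d^2$ for all~$v$, and let $\gamma$ be a family of automorphisms of~$X$ indexed by~$K$. Then every~$\gamma_k$ is the restriction of an automorphism of~$X$. In particular, if $X$ has no involution, then neither has its pullback to~$K$.
\item If $X$ is connected and $V=V(X)$, then the components of $(X\times K)|V$ are the sets $X\times C$, where $C$ is a component of $K|V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Homomorphisms map relaxed solutions to relaxed solutions. For an arc $\alpha\colon u\to v$, every $x\in X_v$ equals a word in $\alpha(X_u)$. Counting the occurrences of~$x$ modulo~$2$ shows that $x\in\alpha(X_u)$.

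(b) Relaxed solutions pull back. Given a relaxed solution of~$K$ and a relaxed solution of~$Y$ over~$K$, replace every letter~$k$ of the first by the value of the second at~$k$. This is a relaxed solution of~$Y$. It passes through~$y$ if the second does and the first passes through the image of~$y$ in~$K$.

(c) Let $G_v$ be the group generated by the~$\gamma_k$ with $k\in K_v$. Since the arcs of~$X$ are surjective, they induce homomorphisms between these groups. The solutions of the resulting diagram~$G$ are automorphisms of~$X$. Extend $\gamma\colon K\to G$ to~$\Phi K$ and apply it to a relaxed solution through~$k$.

(d) Let $\chi$ be the $\Z_2$-valued indicator function of a component. Extend it additively to words in its second argument, and substitute a relaxed solution through $k\in K_v$. The resulting function on $X|V$ is constant along edges, hence constant. At the node~$v$ it equals $\chi(\cdot,k)$. So $X_v\times\{k\}$ lies in a single component, and the claim follows.
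\end{proof}

An instance of \plhoms{2}{F} defines a small diagram~$B^0$. There is a \emph{variable node} for each element of the instance. Its set is~$F$, or a singleton if the element is pinned. There is a \emph{constraint node} for each tuple in a relation of the instance, with one arc for each position of the tuple. Its set is the corresponding relation of~$F$, restricted to respect the pins, and its arcs are the projections. The solutions of~$B^0$ are the homomorphisms we want to count. Starting from $B=B^0$, the algorithm repeatedly performs the first applicable step below.
\begin{enumerate}[label=\arabic*.]
\item If some $B_v$ is empty, output~$0$.
\item If some element is not supported, replace~$B$ by the subdiagram of supported elements.
\item If $B$ has an involution~$\varrho$, replace~$B$ by~$B^\varrho$.
\item If all $B_v$ are singletons, output~$1$.
\end{enumerate}
If no step applies, the algorithm is \emph{stuck}. In that case $B$ is small, supported and non-trivial, and it has no involution.

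\begin{lemma}\label{lem:alg}
The algorithm runs in polynomial time, and its output is correct unless it gets stuck.
\end{lemma}
\begin{proof}
Step~2 preserves the solutions and step~3 preserves their parity. Both shrink~$B$.

Consider a diagram of groups of bounded order. Its solutions form a subgroup of the product of these groups, and imposing one arc at a time passes to subgroups of bounded index. The algorithm of Furst, Hopcroft and Luks~\cite{FHL} thus computes generators for the group of solutions in polynomial time; see also~\cite{FV}. From the generators we obtain the projection to each node, together with a preimage of each of its elements. Applied to~$\Phi B$, this implements step~2.

In step~3 the arcs are surjective. Then $\Aut(B)$ is the group of solutions of the diagram whose group at~$v$ consists of the permutations of~$B_v$ that preserve the kernel of every arc leaving~$v$. If all its projections have odd order, so has $\Aut(B)$. Otherwise we find an automorphism of even order, and a power of it is an involution.
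\end{proof}

\section{Direct factors of supported diagrams}\label{sec:factors}

We analyse the diagrams at which the algorithm gets stuck through the automorphisms of their products with other diagrams.

\begin{definition}
An \emph{automaton} on a supported diagram~$X$ is an automorphism $\pi=(f,g)$ of $X\times W$, where the \emph{alphabet}~$W$ is a supported diagram. Its \emph{slices} at~$v$ are the maps $f_w=f(\cdot,w)\colon X_v\to X_v$ for $w\in W_v$. Its \emph{rank} at~$v$ is the least size of the image of a composition of these slices. The rank is \emph{full} if it equals~$|X_v|$.
\end{definition}

Applying two automata in turn, with separate alphabets $W$ and~$W'$, gives an automaton with alphabet $W\times W'$. Its slices are the compositions of their slices. So the slices at~$v$ of all automata on~$X$ form a monoid~$\mathcal M_v(X)$.

\begin{definition}
Let $X$ be small, supported and non-trivial, without involutions. We call~$X$ \emph{prime} if every automaton on~$X$ has full rank at all nodes or rank~$1$ at all nodes. We call~$X$ \emph{local} if it is connected and every member of every $\mathcal M_v(X)$ is bijective or has a constant power.
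\end{definition}

A supported diagram~$W$ need not have a solution. To supply solutions, let $W^{(n)}$ be the subdiagram of~$W^n$ whose elements at~$v$ are the tuples that contain every element of~$W_v$. In the pullback of~$W$ to~$W^{(n)}$, the $n$ projections are solutions that cover all elements. However, $W^{(n)}$ need not be supported. The next lemma takes us back to supported diagrams.

A surjection $[n]\to[j]$ is \emph{rigid} if its values first occur in increasing order. We use the dual Ramsey theorem of Graham and Rothschild~\cite{GR}: for all $j\le\ell$ and~$c$ there is an~$n$ such that, for every $c$-colouring of the rigid surjections $[n]\to[j]$, there is a rigid surjection $\psi\colon[n]\to[\ell]$ for which all $\varphi\circ\psi$, with $\varphi\colon[\ell]\to[j]$ rigid, have the same colour. By iteration, one~$\psi$ can serve all $j\le\ell$ at once.

\begin{lemma}\label{lem:ramsey}
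Let $W$ be supported.
\begin{enumerate}
\item If $\bar w\in W_v^j$ and $n\ge j+|W|$, then $W^{(n)}$ has a relaxed solution of exponent sum~$1$ whose value at~$v$ is a word in tuples that start with~$\bar w$.
\item If a diagram~$\Sigma$ receives a homomorphism from every~$W^{(n)}$, then it has a supported subdiagram.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose $n$ relaxed solutions of~$W$. Let the first~$j$ pass through $w_1,\dots,w_j$, and let each element of~$W$ lie on one of the others. The substitution in Lemma~\ref{lem:supp}(b) combines them into a relaxed solution of~$W^n$. If the $i$-th one passes through $w\in W_u$, then all letters at~$u$ have $i$-th entry~$w$. So all letters lie in~$W^{(n)}$, and those at~$v$ start with~$\bar w$.

(b) Let $\ell=2|W|$, let $n$ be large and let $h\colon W^{(n)}\to\Sigma$. A tuple in $W^{(n)}_v$ is uniquely of the form $o\circ\varphi$, where $\varphi$ is rigid and $o$ enumerates~$W_v$ in order of first occurrence. Colour~$\varphi$ by the list of all values $h(o\circ\varphi)$, and take~$\psi$ from the dual Ramsey theorem. Then $h'(k)=h(k\circ\psi)$ is a homomorphism $W^{(\ell)}\to\Sigma$, and $h'(k)$ depends only on the order of first occurrences in~$k$. Apply~(a) with this order as~$\bar w$. The image under~$h'$ of the resulting relaxed solution passes through $h'(k)$. So the image of~$h'$ is supported.
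\end{proof}

The following lemma is our substitute for Fitting's lemma.

\begin{lemma}\label{lem:fitting}
Let an automaton on~$X$ have rank~$r_v$ at each node~$v$. There are a supported diagram~$\Sigma$, equivalence relations~$\nu_k$ on~$X_v$ for $k\in\Sigma_v$, and a family~$\sigma$ of automorphisms of~$X^2$ indexed by~$\Sigma$, such that the following hold.
\begin{enumerate}
\item Each arc~$\alpha$ maps $\nu_k$ into~$\nu_{\alpha k}$, and $\nu_k$ has $r_v$ classes.
\item The map~$\sigma_k$ preserves the $\nu_k$-class of the first coordinate, and $\sigma_k(x,y)=(y,x)$ for $(x,y)\in\nu_k$.
\item If $r_v=1$, then $|\Sigma_v|=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi=(f,g)$ be the automaton and $W$ its alphabet. We first pull everything back to~$W^{(n)}$, so that every element of~$W$ lies on a solution. Each solution~$w$ gives an endomorphism~$f_w$ of~$X$. Some composition of these has an image of the least possible size at all nodes at once. Let $e$ be an idempotent power of it, and let $E=e(X)$. By minimality, every composition of slices at a node is injective on~$E$.

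Fix a marked diagram $(J,\bar u)$ and a homomorphism $t\colon J\to E$. We claim that there is a number~$\lambda$ with
\begin{equation}\label{eq:friedman}
\bigl|\{s\in\Hom(J,X): s(\bar u)=\bar x,\ e\circ s=t\}\bigr|=\lambda\,J_X(\bar x)
\quad\text{whenever } e\bar x=t(\bar u).
\end{equation}
We adapt the argument of Friedman~\cite{Fri}. Partition $\Hom(J,X)$ into \emph{cells}~$\Omega_{\bar x}$, and $\Hom(J,W)$ into cells~$\Omega'_{\bar w}$, according to the values on~$\bar u$. The \emph{density} of a subset of a cell is its size divided by the size of the cell. Every $c\in\Hom(J,W)$ defines a \emph{move} $s\mapsto f(s,c)$, which maps cells into cells. Reachability by moves is symmetric, because $\pi$ has finite order. Let $O$ be the set reachable from~$t$. Call a subset of~$O$ \emph{collapsible} if it lies in one cell and some sequence of moves is constant on it. Let $\lambda$ be the largest density of a collapsible set.

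Suppose that $\Omega_{\bar x}$ and $\Omega'_{\bar w}$ are non-empty and that $\pi(\bar x,\bar w)=(\bar x',\bar w')$. Then $\pi$ induces a bijection
\[
\Omega_{\bar x}\times\Omega'_{\bar w}\to\Omega_{\bar x'}\times\Omega'_{\bar w'}.
\]
So the density of a set $A\subseteq\Omega_{\bar x'}$ is the average, over the moves $c\in\Omega'_{\bar w}$, of the density of its preimage in~$\Omega_{\bar x}$. Preimages of collapsible sets are collapsible. Hence, if $A$ is collapsible of density~$\lambda$, then so is each of these preimages. The same follows for sequences of moves.

Moving~$t$ into a collapsible set of density~$\lambda$ and taking the preimage, we find such a set~$A$ that contains~$t$. Sequences of moves are injective on $\Hom(J,E)$, so $A\cap\Hom(J,E)=\{t\}$. Now $s\mapsto e\circ s$ is a sequence of moves. The preimage of~$A$ under it in~$\Omega_{\bar x}$ is the set in~\eqref{eq:friedman}, which proves the claim.

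Regard $X^2$ as a diagram over~$E$ through $(x,y)\mapsto ex$. List all pairs with $ex=ey$ as $(\bar x,\bar y)$. By~\eqref{eq:friedman}, a marked diagram $t\colon J\to E$ has $\lambda J_X(\bar x)J_X(\bar y)$ homomorphisms over~$E$ to~$X^2$, whether $X^2$ is marked by $(\bar x,\bar y)$ or by $(\bar y,\bar x)$. Lemma~\ref{lem:lovasz}(a) gives an automorphism~$\sigma$ over~$E$ that swaps these pairs. So (a) and~(b) hold with the index diagram~$W^{(n)}$ and with $\nu_k=\ker e_k$.

Finally, let $\Sigma_v$ be the finite set of pairs $(\nu_k,\sigma_k)$ that occur for some~$n$ and some $k\in W^{(n)}_v$. The pair at~$k$ determines the pair at~$\alpha k$. Indeed, $\alpha$ is surjective, and $\ker e_{\alpha k}$ is the equivalence relation generated by $\alpha(\ker e_k)$. So $\Sigma$ is a diagram that receives a homomorphism from every~$W^{(n)}$. If $r_v=1$, then only one pair is possible at~$v$. Pass to a supported subdiagram by Lemma~\ref{lem:ramsey}(b).
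\end{proof}

\begin{lemma}\label{lem:local}
Every prime diagram is local.
\end{lemma}
\begin{proof}
Let $X$ be prime, let $V=V(X)$, and let $C$ be a component of $X|V$. Swapping the pairs in $C\times C$ and fixing all other pairs is an automorphism of~$X^2$, and hence an automaton. If it has rank~$1$ everywhere, then $C$ is all of $X|V$. Otherwise it has full rank, and $C$ has at most one element at each node. Suppose that the latter holds for all components. Take two components that meet the same node. As the arcs are surjective, they meet exactly the same nodes, and exchanging them is an involution. This contradiction shows that $X$ is connected.

Next we show that every automaton $\pi=(f,g)$ with alphabet~$W$ yields a family~$\sigma$ of automorphisms of~$X^2$ indexed by~$W$ with
\begin{equation}\label{eq:swap}
\sigma_w(x,y)=
\begin{cases}
(y,x)&\text{if } f_wx=f_wy,\\
(x,y)&\text{if } f_wx=x \text{ and } f_wy=y.
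\end{cases}
\end{equation}
By Lemma~\ref{lem:cancel}, with the factors interchanged, some automorphism of $X\times W$ preserves the first coordinate and agrees with~$\pi$ wherever $f_wx=x$. Following~$\pi$ by its inverse does not change~$f$. So we may assume that $\pi$ fixes all such $(x,w)$. Now apply~$\pi$ to both factors of $(X\times W)^2$, exchange the two $W$-coordinates, and apply~$\pi^{-1}$ to both factors, in the manner of Bennett's reversible computation~\cite{Ben}. In the first case of~\eqref{eq:swap} this maps $(x,w,y,w)$ to $(y,w,x,w)$. In the second case it fixes $(x,w,y,w)$. Lemma~\ref{lem:cancel} gives a family indexed by~$W^2$, and its restriction to the diagonal satisfies~\eqref{eq:swap}.

Suppose that $X$ is not local. Then some $\mathcal M_v(X)$ contains an idempotent~$e$ whose image~$E$ satisfies $2\le|E|<|X_v|$. By~\eqref{eq:swap} and Lemma~\ref{lem:supp}(c), there is an automorphism of~$X^2$ that, at the node~$v$, fixes $E^2$ pointwise and swaps the pairs with $ex=ey$. As an automaton it does not have full rank at~$v$, so it has rank~$1$. For some~$n$, its $n$-fold composition with alphabet~$X^n$ therefore has a constant slice at some $w_1\in X_v^n$. Its slice at any $w_0\in E^n$ fixes~$E$ pointwise.

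Apply~\eqref{eq:swap} to this composition and follow it by the swap of~$X^2$. We obtain a family~$\tau$ indexed by~$X^n$ such that $\tau_{w_1}$ is the identity and $\tau_{w_0}$ swaps all pairs in~$E^2$. Call $w\in X^n|V$ \emph{good} if, for each~$y$, the first coordinate of $\tau_w(x,y)$ is injective in~$x$. Then $w_1$ is good and $w_0$ is not. For an edge $\{w,\alpha w\}$, Lemma~\ref{lem:supp}(c) gives an automorphism of~$X^2$ that restricts to~$\tau_w$, and hence also to~$\tau_{\alpha w}$. Its rank is full at both nodes or~$1$ at both. So $w$ is good if and only if $\alpha w$ is. This is a contradiction, as $X^n|V$ is connected by Lemma~\ref{lem:supp}(d).
\end{proof}

\begin{lemma}\label{lem:constant}
Let $X$ be local and let $(f,g)$ be an automaton with alphabet~$W$. On each component of $W|V(X)$, either all slices~$f_w$ are bijective or none is.
\end{lemma}
\begin{proof}
We have $\alpha f_w=f_{\alpha w}\alpha$ with $\alpha$ surjective. If $f_w$ is bijective, so is~$f_{\alpha w}$. Otherwise $f_w$ has a constant power, and then so has~$f_{\alpha w}$.
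\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{prop:factor}
Let $B$ be small, supported and non-trivial, without involutions. After replacing~$B$ by its pullback to a suitable supported diagram, it has a local subdiagram~$X$ with the following property. Let $V=V(X)$, let $C$ be the component of $B|V$ that contains $X|V$, and let $L$ be the subdiagram of~$B$ that consists of~$C$ and all elements at nodes outside~$V$. Then $L\cong R\times X$ for some~$R$, and both $R$ and~$X$ have a solution.
\end{proposition}
\begin{proof}
Call a subdiagram $X\subseteq Y$ \emph{exchangeable} if some automorphism of $X\times Y$ swaps all pairs in~$X^2$. This property is preserved by pullbacks.

\emph{Finding a prime subdiagram.}
Start with $X=B$. If $X$ is not prime, apply Lemma~\ref{lem:fitting} to an automaton that shows this. Let $T$ be the quotient of $\Sigma\times X$ by the relations~$\nu_k$. It is supported. Let $X'$ be $\Sigma\times X$ regarded as a diagram over~$T$, so that its sets are the classes of the~$\nu_k$. It is a subdiagram of the pullback of~$X$ to~$T$, and $\sigma$ shows that it is exchangeable. It is non-trivial, since the rank is not full everywhere. It has no involution, by Lemma~\ref{lem:supp}(c).

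To see that $X'$ is supported over~$T$, let $f_k$ be the first component of~$\sigma_k$. Given a class of~$\nu_k$ and a tuple $\bar y\in X_v^{(n)}$, apply $f_k(\cdot,y_n),\dots,f_k(\cdot,y_1)$, in this order, to an element of the class. All these maps preserve the class, and $f_k(\cdot,y)$ sends the class of~$y$ to~$y$. So the result does not depend on the element chosen, and it is~$y_1$ if $y_1$ lies in the class. This defines a homomorphism $T\times X^{(n)}\to X'$ over~$T$. Lemma~\ref{lem:ramsey}(a), with $j=1$, now gives a relaxed solution through any element of~$X'$.

We replace $X$ by~$X'$ and repeat. In each round, a node of rank~$1$ is replaced by one node with the same set. Every other node, and there is at least one, is replaced by nodes with smaller sets. If $n_i$ is the number of sets of size~$i$, then $(n_d,\dots,n_1)$ decreases lexicographically. So we reach a prime diagram~$X$, which is local by Lemma~\ref{lem:local}.

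We pull back once more, to~$X$ itself, so that $X$ acquires a solution~$x_0$. By Lemma~\ref{lem:supp} it remains supported, connected and without involutions. It remains local, since automata on the pullback are automata on the original diagram. By Lemma~\ref{lem:supp}(b), all these pullbacks together are a pullback to one supported diagram. We now have a chain $X\subseteq\dots\subseteq B$ in which each member is exchangeable in the next.

\emph{Transitivity.}
Let $X\subseteq Y$ and $Y\subseteq Z$ be exchangeable by means of $\sigma'$ and~$\sigma$. On $X\times Y\times Z$, the automorphism $\sigma^{-1}\sigma'\sigma$ maps $(x,y,x')$ to $(x',y,x)$ whenever $x'\in X$. Lemma~\ref{lem:cancel} gives a family of automorphisms of $X\times Z$ indexed by~$Y$. Its value on the solution~$x_0$ shows that $X$ is exchangeable in~$Z$. By induction there is $\sigma=(f,g)\in\Aut(X\times B)$ that swaps all pairs in~$X^2$.

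\emph{The product.}
By Lemma~\ref{lem:supp}(d), $X\times C$ is a component of $(X\times B)|V$. It contains fixed points of~$\sigma$, so $\sigma$ preserves $X\times L$. The maps $x\mapsto f(x',g(x,y))$ are the slices of the automaton
\[
(x,x',y)\mapsto\bigl(f(x',g(x,y)),\ f(x,y),\ g(x',g(x,y))\bigr)
\]
with alphabet $X\times B$. They are the identity for $y\in X$. By Lemma~\ref{lem:constant} they are bijective for all $y\in L$. Let $\varphi=f(x_0,\cdot)\colon L\to X$. Then $\mu(x,y)=(\varphi(g(x,y)),y)$ is an automorphism of $X\times L$, and the first coordinate of $\mu\sigma^{-1}(x,y)$ is~$\varphi(y)$. With $R=\varphi^{-1}(x_0)$, the map $\mu\sigma^{-1}$ thus restricts to an isomorphism from $X\times R$ onto $\{x_0\}\times L$. Finally, $x_0$ is a solution of~$R$.
\end{proof}

\section{Hardness modulo 2}\label{sec:hard}

Suppose that the algorithm gets stuck on some instance. Apply Proposition~\ref{prop:factor} to its last diagram. Until the proof of Theorem~\ref{thm:stuck}, $B$ denotes the pullback, which is again supported and has no involution. We identify $L$ with $R\times X$. Distinct tuples at a constraint node differ in some entry, so we can fix a node $v\in V$ that lies over a variable node.

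Let $R^\circ$ arise from~$R$ by collapsing each set outside~$V$ to a point. The graph $R^\circ|V$ is connected, being a quotient of~$C$. Moreover, $R^\circ$ is supported. Indeed, take a relaxed solution of~$B$ through an element of~$C$, delete the letters outside~$C$ at the nodes of~$V$, and project to~$R$. The exponent sum is~$1$ throughout the connected set~$V$, so this extends to a relaxed solution of~$R^\circ$.

Let $\theta$ be the least equivalence relation on~$X_v$ for which the image of each non-bijective member of $\mathcal M_v(X)$ lies in one class.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item The relation~$\theta$ has at least two classes.
\item No homomorphism $\delta\colon X^2\to X$ is bijective in each argument for all values of the other.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The non-bijective members of $\mathcal M_v(X)$ form a finite semigroup~$\mathcal S$ whose idempotents are constant. Every sufficiently long product in a finite semigroup has an idempotent subproduct, so all sufficiently long products in~$\mathcal S$ are constant. Suppose that $\theta$ has one class. We claim that, for every~$n$, any two elements of~$X_v$ are joined by a chain of overlapping images of products of length~$n$. For $n=1$ this is the assumption. Applying $s\in\mathcal S$ to the chains for~$n$ joins any two elements of $s(X_v)$ by a chain for $n+1$, and the claim follows. For large~$n$ it contradicts $|X_v|\ge2$.

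(b) Suppose that $\delta$ exists and let $J$ be any diagram. Each $c\in\Hom(J,X)$ gives a permutation $s\mapsto\delta(c,s)$ of the non-empty set $\Hom(J,X)$. By Lemma~\ref{lem:supp}(c), it acts on the value at each element of~$J$ as an automorphism of~$X$ does. So these permutations generate a group of odd order. This group is transitive, since $c\mapsto\delta(c,s)$ is a bijection. Hence $|\Hom(J,X)|$ is odd for all~$J$. Lemma~\ref{lem:lovasz}(b) gives $X\cong\one$, a contradiction.
\end{proof}

Let $N$ be the group of permutations of~$X_v$ that preserve every $\theta$-class and extend to automorphisms of~$X$. It has odd order and at least two orbits. For a node~$u$, let $\Gamma_u$ be the group of permutations~$\gamma$ of~$R_u$ for which $\gamma\times\mathrm{id}$ extends from~$L_u$ to an automorphism of~$B$. It has odd order as well.

For $m\ge1$ let $Y_m=R\times X^m$. We embed $L$ in~$Y_m$ by $(r,x)\mapsto(r,x,\dots,x)$. Let $A_m$ be the group of automorphisms of~$Y_m$ that fix~$L$ pointwise. It contains the group~$S_m$ of permutations of the $X$-coordinates. For $\pi\in A_m$ we write $\pi_j$ for its $j$-th $X$-coordinate.

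\begin{lemma}\label{lem:KS}
Let $\pi\in A_m$.
\begin{enumerate}
\item There is a permutation~$\kappa$ of~$[m]$ such that $\pi_j(r,\bar x)\in Nx_{\kappa(j)}$ for all~$j$ and all $(r,\bar x)$ at the node~$v$.
\item We have $\pi=\gamma\mu$ with $\gamma,\mu\in A_m$, where $\mu$ preserves the $R$-coordinate and $\gamma$ is a family of automorphisms of~$R$ indexed by~$X^m$ whose members lie in the groups~$\Gamma_u$.
\item If $\pi$ is an involution, then it is conjugate in~$A_m$ to an element of~$S_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maps obtained from~$\pi_j$ by fixing all arguments except~$x_i$ are, at the nodes of~$V$, the slices of an automaton with alphabet $R^\circ\times X^{m-1}$. By Lemmas~\ref{lem:supp}(d) and~\ref{lem:constant}, either all of them are bijective or none is. In the second case, changing~$x_i$ does not change the $\theta$-class of~$\pi_j$. Since $\pi_j(r,x,\dots,x)=x$, Lemma~\ref{lem:theta}(a) shows that the first case holds for some~$i$. It holds for only one~$i$, as otherwise substituting solutions for the remaining arguments would contradict Lemma~\ref{lem:theta}(b). Set $\kappa(j)=i$.

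Write $\pi_j(r,\bar x)=\beta_{r,\bar z}(x_i)$, where $\bar z$ lists the other $X$-coordinates, and let $\bar z_0=(x_i,\dots,x_i)$. At the node~$v$, the permutation $\beta_{r,\bar z}\beta_{r,\bar z_0}^{-1}$ preserves all $\theta$-classes. It lies in~$N$ by Lemma~\ref{lem:supp}(c), and it maps $x_i$ to $\pi_j(r,\bar x)$. This proves the formula in~(a). As $N$ has at least two orbits, the formula determines~$\kappa$. So composing automorphisms composes the maps~$\kappa$, in reverse order, and each~$\kappa$ is a permutation.

Let $A^{(j)}$ be the subgroup of those~$\pi$ that have $\kappa=\mathrm{id}$ and preserve $x_1,\dots,x_j$. Let $P_j\le A^{(j-1)}$ be the group of all elements of~$A_m$ that change only~$x_j$. It has odd order by Lemma~\ref{lem:supp}(c). For $\pi\in A^{(j-1)}$, the map~$\mu$ that replaces $x_j$ by $\pi_j(r,\bar x)$ lies in~$P_j$, and $\pi\mu^{-1}\in A^{(j)}$. Hence
\[
A^{(j-1)}=A^{(j)}P_j\qquad\text{and}\qquad A_m=A^{(m)}P_m\cdots P_1S_m .
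\]
An element of~$A^{(m)}$ is a family~$\gamma$ of automorphisms of~$R$ indexed by~$X^m$. It is trivial outside~$V$, where $Y_m$ coincides with~$L$. So $\gamma\times\mathrm{id}$, extended by the identity outside~$C$, is a family of automorphisms of~$B$. By Lemma~\ref{lem:supp}(c) the members of~$\gamma$ lie in the groups~$\Gamma_u$. This proves~(b), and it shows that $A^{(m)}$ has odd order. By downward induction all~$A^{(j)}$ have odd order. Thus $S_m$ has odd index in~$A_m$, and (c) follows from Sylow's theorem.
\end{proof}

A \emph{test} is a diagram~$J$ with a homomorphism $\iota\colon L\to J$ and two terminals in~$J_v$, such that $J$ is covered by the images of homomorphisms $Y_m\to J$ that extend~$\iota$. Its marks are the terminals and the images of the elements of~$L$. Quotients and gluings of tests are tests.

For $\bar r\in R_v^2$, let $J_R(\bar r)$ be the number of homomorphisms $s\colon J\to R$ that map the terminals to~$\bar r$ and for which $s\iota$ is the projection. Define $J_X(q)$ for $q\in X_v^2$ in the same way. For a non-empty list $Q=(q_1,\dots,q_m)$ in~$X_v^2$, let $Y(\bar r,Q)$ be the test~$Y_m$ whose pair of terminals has the coordinates $\bar r,q_1,\dots,q_m$. The number of marked homomorphisms from~$J$ to $Y(\bar r,Q)$ is
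\begin{equation}\label{eq:product}
J_R(\bar r)\prod_{i=1}^mJ_X(q_i).
\end{equation}
Let $\Lambda_J$ be the group of families of automorphisms of~$R$ indexed by~$J$ that are trivial on~$\iota(L)$ and whose members lie in the groups~$\Gamma_u$. It has odd order. It acts on~$R_v^2$ through its members at the terminals, and this action preserves~$J_R$.

\begin{lemma}\label{lem:invariants}
Suppose that, for every test, the numbers of homomorphisms to $Y(\bar r,Q)$ and to $Y(\bar r',Q')$ have the same parity. Then $Q$ and~$Q'$ meet the same orbits of $N\times N$. If these numbers are odd for the test~$J$, then $\bar r$ and~$\bar r'$ lie in the same orbit of~$\Lambda_J$.
\end{lemma}
\begin{proof}
Assume first that the two marked diagrams are isomorphic. Then $Q$ and~$Q'$ have the same length~$m$, and the isomorphism is some $\pi\in A_m$. Lemma~\ref{lem:KS}(a) gives the first conclusion. For the second, write $\pi=\gamma\mu$ as in Lemma~\ref{lem:KS}(b) and take a homomorphism $s\colon J\to Y(\bar r,Q)$. Pulling~$\gamma$ back along the $X^m$-part of~$\mu s$ gives an element of~$\Lambda_J$ that maps $\bar r$ to~$\bar r'$.

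Now suppose that $Y(\bar r,Q)$ has an involution. By Lemma~\ref{lem:KS}(c), it is isomorphic to some $Y(\bar r'',Q'')$ on which this involution permutes coordinates. The coordinates it exchanges carry equal entries of~$Q''$, and passing to the fixed points just deletes such repetitions. By Lemma~\ref{lem:fix} this preserves the parity of~\eqref{eq:product}. By the first paragraph it preserves the orbits in both conclusions. Repeating this on both sides, we reach two marked diagrams without involutions. Their quotients are tests, so they are isomorphic by Lemma~\ref{lem:lovasz}(b).
\end{proof}

Fix two orbits $O_0\ne O_1$ of~$N$ and let $Q=(O_0\cup O_1)^2\setminus O_1^2$.

\begin{lemma}\label{lem:test}
There are a test~$J$ and sets $T_1,T_2\subseteq R_v$ of odd size such that $J_X$ is odd exactly on~$Q$ and $J_R$ is odd exactly on $T_1\times T_2$.
\end{lemma}
\begin{proof}
Fix any~$\bar r$. The set~$Q$ is a union of orbits of $N\times N$. So for each $q\in X_v^2\setminus Q$, Lemma~\ref{lem:invariants} gives a test that distinguishes $Y(\bar r,Q)$ from $Y(\bar r,Q\cup\{q\})$. By~\eqref{eq:product}, this test is odd at~$\bar r$ and on~$Q$, and even at~$q$. Gluing these tests gives a test~$J$ for which $J_X$ is odd exactly on~$Q$, and for which the set~$S$ where $J_R$ is odd is non-empty. Among all such tests, choose~$J$ with $S$ smallest.

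Let $\bar r,\bar r'\in S$. No test distinguishes $Y(\bar r,Q)$ from $Y(\bar r',Q)$, since gluing it to~$J$ would make $S$ smaller and leave it non-empty. By Lemma~\ref{lem:invariants}, the invariant set~$S$ is a single orbit of~$\Lambda_J$. Hence $|S|$ is odd.

Let $(r_1,r_2)\in S$ and $a\in O_0$. Attach a second copy of~$J$ to~$J$ along~$L$ and the first terminal, and identify the second terminal of the new copy with $\iota(r_2,a)$. The resulting test~$J'$ satisfies
\[
J'_X(x,y)=J_X(x,y)J_X(x,a)\qquad\text{and}\qquad J'_R(r,r')=J_R(r,r')J_R(r,r_2).
\]
So $J'_X$ is odd exactly on~$Q$, and $J'_R(r_1,r_2)$ is odd. By minimality, $(r,r')\in S$ implies $(r,r_2)\in S$. Thus $S$ is a product $T_1\times T_2$.
\end{proof}

\begin{theorem}\label{thm:stuck}
If the algorithm gets stuck on some instance, then $F$ has a $P_4$-gadget.
\end{theorem}
\begin{proof}
Take $J$ from Lemma~\ref{lem:test}. Let $\hat J$ be obtained by gluing a copy of~$B$ to~$J$ along~$L$, and pin every element of this copy to itself. Since each $Y_m|V$ is connected, every homomorphism $\hat J\to B$ that respects the pins maps~$J$ into~$L$. So the pairs of values of the terminals that have an odd count are
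\[
\bigl((r_1,x_1),(r_2,x_2)\bigr)\quad\text{with } r_1\in T_1,\ r_2\in T_2,\ (x_1,x_2)\in Q .
\]
Apart from isolated vertices, this bipartite graph is~$P_4$ with its four vertices replaced by the sets $T_i\times O_j$. These sets have odd size and consist of twins. Transpositions of twins therefore reduce the graph to~$P_4$ and isolated vertices.

Each homomorphism from $Y_m=L\times X^{m-1}$ to~$J$ that extends~$\iota$ extends further to a homomorphism $B\times X^{m-1}\to\hat J$, by projecting the remaining elements to~$B$. The images cover~$\hat J$, so $\hat J$ is supported. We now forget the pullback. By Lemma~\ref{lem:supp}(b), $\hat J$ is a supported diagram of the original shape, and the counts above are those for the last diagram of the algorithm.

Let $B^0\supset B^1\supset\dots\supset B^t$ be the diagrams computed by the algorithm, and let $G_i$ be the bipartite graph that $\hat J$ defines in~$B^i$. All pins lie in~$B^t$. If $B^{i+1}$ comes from step~2, then every homomorphism $\hat J\to B^i$ maps into~$B^{i+1}$. So $G_i$ and $G_{i+1}$ differ only in isolated vertices. If $B^{i+1}$ comes from step~3, then the involution induces a side-preserving automorphism of~$G_i$ of order at most~$2$. By Lemma~\ref{lem:fix}, its fixed points induce~$G_{i+1}$. Hence $G_0$ reduces to~$P_4$ and isolated vertices.

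Finally, $\hat J$ describes a partially $F$-labelled structure. Its elements are those of~$\hat J$ at variable nodes, its tuples are given by the elements at constraint nodes, and its pins are those of~$\hat J$ together with those inherited from the instance. Its homomorphisms to~$F$ are the pinned homomorphisms $\hat J\to B^0$. So it is a $P_4$-gadget.
\end{proof}

\section{Dichotomy theorems}\label{sec:dichotomy}

\begin{restated}{thm:main}
If no order~$2^r$ reduced form of the structure~$H$ has a $P_4$-gadget, then \homs{2^r}{H} is computable in polynomial time; otherwise it is $\nump{2^r}$-complete. It is decidable which case holds.
\end{restated}
\begin{proof}
By Theorem~\ref{thm:powers} and Section~\ref{sec:modular}, it suffices to classify the problems \plhoms{2}{F}. If $F$ has no $P_4$-gadget, then Theorem~\ref{thm:stuck} and Lemma~\ref{lem:alg} give a polynomial time algorithm.

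Suppose that $F$ has a $P_4$-gadget. Its terminals are distinct and unpinned, as otherwise its graph would contain no~$P_4$. We reduce from the problem of Theorem~\ref{thm:bis} with $a=b=1$. A bipartite graph~$G$ with an isolated vertex has an even number of independent sets. For any other~$G$, replace each edge by a copy of the gadget. By Lemma~\ref{lem:fix}, the number of homomorphisms from the result to~$F$ has the same parity as the number of side-preserving homomorphisms $G\to P_4$. These correspond to the independent sets of~$G$, by taking the preimage of the two ends of~$P_4$.

The reduced forms of~$H$ can be listed. To decide whether $F$ has a gadget, it suffices to decide which non-empty relations $\rho\subseteq F^2$ occur as edge sets in Definition~\ref{def:gadget}. By gluing, $\rho$ occurs if and only if, for each $q\notin\rho$, some~$J$ has odd counts on~$\rho$ and an even count at~$q$. Mark the direct power~$F^\rho$ with its constant tuples and the two projections $\rho\to F$. The condition then says that some~$J$ distinguishes $F^\rho$ from $F^{\rho\cup\{q\}}$ modulo~$2$. By Lemmas~\ref{lem:fix} and~\ref{lem:lovasz}(b), we can decide this by reducing both until they have no involution and testing for isomorphism.
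\end{proof}

Corollary~\ref{cor:graphs} follows by the Chinese remainder theorem, using Theorem~\ref{thm:main} for the power of~$2$ in~$k$ and Theorem~\ref{thm:BK} for each odd prime factor.

For forests, the pinned problem can be classified modulo every prime. The hardness part of the next proof is the construction of G\"obel, Lagodzinski and Seidel~\cite{GLS}, which needs less than the absence of automorphisms of order~$p$.

\begin{lemma}\label{lem:forests}
Let $F$ be a forest and $p$ a prime. If $F$ is $p$-prunable, then \plhoms{p}{F} is computable in polynomial time; otherwise it is $\nump{p}$-complete.
\end{lemma}
\begin{proof}
Let $Y$ be a set of $p$ leaves with a common neighbour~$y$. By Lemma~\ref{lem:fix}, an input with no pin in~$Y$ has congruent counts for $F$ and for $F-Y$. A vertex pinned in~$Y$ can be deleted after pinning its neighbours to~$y$; if this conflicts with another pin, the count is~$0$. So the problems for $F$ and for $F-Y$ are equivalent, and we may assume that no such~$Y$ exists.

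Suppose that all components of~$F$ are stars. For a connected input with an edge, choose a star and the side of the input that is mapped to its centre. The remaining choices are independent, so the count is easy to compute.

Otherwise, take a longest path $x_{-1}x_0\cdots x_\ell$ in a component that is not a star, so that $\ell\ge2$. The neighbours of~$x_0$ other than~$x_1$ are leaves, and hence $2\le\deg x_0\le p$. The same holds for~$x_{\ell-1}$. Let $j\ge1$ be least with $\deg x_j\not\equiv1\pmod p$.

Given a bipartite graph with sides $V_L,V_R$, replace each edge by a path of length~$j$. Join~$V_L$ to a new vertex pinned to~$x_0$, and $V_R$ to a new vertex pinned to~$x_j$. Let $y$ be a neighbour of~$x_0$ and $z$ a neighbour of~$x_j$, and consider the walks of length~$j$ from $y$ to~$z$. There is none if $y\ne x_1$ and $z\ne x_{j-1}$. There is one if exactly one of $y=x_1$ and $z=x_{j-1}$ holds. If both hold, their number is $1+\sum_{0<i<j}(\deg x_i-1)\equiv1\pmod p$. So the number of homomorphisms is congruent to the sum in Theorem~\ref{thm:bis}, with $a=\deg x_0-1$ and $b=\deg x_j-1$.
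\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
By the Chinese remainder theorem and Theorem~\ref{thm:powers}, \homs{k}{H} is equivalent to the collection of problems \plhoms{p_i}{F}, where $F$ is an order~$p_i^{r_i}$ reduced form of~$H$. Each such~$F$ is a forest, so Lemma~\ref{lem:forests} applies.
\end{proof}

The proof only uses that the reduced forms are forests. For prime~$k$ it recovers the main theorem of~\cite{GLS}, since $H^{*p}$ never has $p$ leaves with a common neighbour.

\section{Odd prime powers}\label{sec:odd}

For an odd prime~$p$, the absence of automorphisms of order~$p$ in a non-trivial supported diagram does not imply hardness. A single unconstrained variable with two values is a counterexample. Parts of this kind act as weights in~$\Z_p$, and we do not have a weighted version of Proposition~\ref{prop:factor}.

The next proposition shows that restricting the target to graphs does not avoid the difficulty. It uses an incidence graph, as in the encodings of Feder and Vardi~\cite{FV}.

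\begin{proposition}\label{prop:universal}
For every prime~$p$ and every structure~$A$, there are a graph~$H$ and an integer~$r$ such that \homs{p^r}{H} and \homs{p}{A} are polynomial time Turing equivalent.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:powers}, \homs{p}{A} is equivalent to \plhoms{p}{F} with $F=A^{*p}$. If $p^r\nmid|\Aut(H)|$, then $H$ is one of its own order~$p^r$ reduced forms. By Lemma~\ref{lem:fix}, the pinned problems for the other forms reduce to the one for~$H$. So it suffices to find a graph~$H$ for which \plhoms{p}{H} and \plhoms{p}{F} are equivalent.

Let $S$ be the graph with the following vertex classes: $F$, each relation~$R$ of~$F$, and $R\times\{i\}$ for each position~$i$ of~$R$. The vertex $(t,i)$ is adjacent to $t$ and to~$t_i$. To form~$H$, replace each vertex of~$S$ by $p$ twin copies. Then add $p$ \emph{markers} for each class, each adjacent to the first copies of all vertices of that class.

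An instance over~$F$ is encoded by its own incidence graph, in which every vertex is joined to a vertex pinned to a marker of the appropriate class.

Conversely, take an instance over~$H$. The markers of a class are twins, so the homomorphisms that map some unpinned vertex to a marker cancel modulo~$p$. If an unpinned vertex has no neighbour pinned to a marker, then rotating the $p$ copies at this vertex cancels all remaining homomorphisms. Otherwise every unpinned vertex is confined to the first copies of one class. We are then counting homomorphisms to~$S$ with prescribed classes and pins. Replace each vertex of class $R$ or $R\times\{i\}$ by a tuple of new elements in the relation~$R$. Every edge is now either unsatisfiable or identifies elements, and we obtain an instance of \plhoms{p}{F}.
\end{proof}

Pins can be expressed by unary relations. So Theorem~\ref{thm:powers} and Proposition~\ref{prop:universal} show that, for each prime~$p$, a dichotomy for all graphs modulo all powers of~$p$ is equivalent to a dichotomy for all structures modulo~$p$. Theorem~\ref{thm:main} establishes both for $p=2$. For odd~$p$ they remain open.

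\end{document}
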